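\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\sg}{\mathfrak{s}}

\begin{document}

\title{Finite Time Blow-up near Couette Flow in Stratified Fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the two dimensional inviscid Boussinesq equations near the stably stratified Couette flow, without forcing or boundary. The linearized equations show inviscid damping for every positive Richardson number. When the Richardson number is less than $1/4$, we prove that there are nevertheless smooth perturbations, arbitrarily small in any given Sobolev norm, which blow up in finite time. When it is at least $1/4$, we obtain blow-up from smooth perturbations that are arbitrarily small in the Lipschitz norm and in $H^1$.
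\end{abstract}

\section{Introduction}

The stability of a Couette flow $(Ry,0)$ in a fluid of density proportional to $1-\beta y$ has been studied since Taylor (\cite{taylor}). It depends on the Richardson number $B^2=\beta\mathfrak g/R^2$, where $\mathfrak g$ is the gravitational constant. We use the Boussinesq approximation, measure time in units of $1/R$, and write the velocity as $(y,0)+u$ and the buoyancy as $B^2y+\theta$. On $D=\mathbb T\times\mathbb R$ the perturbation satisfies
\begin{equation}\label{bou}
\begin{aligned}
(\partial_t+y\partial_x)u+u_2e_1+\nabla p&=\theta e_2-u\cdot\nabla u,\qquad \nabla\cdot u=0,\\
(\partial_t+y\partial_x)\theta+B^2u_2&=-u\cdot\nabla\theta .
\end{aligned}
\end{equation}
The linearized problem is well understood. Following Hartman (\cite{hartman}) and others, Yang and Lin (\cite{YL}) proved that for Sobolev data the nonzero modes of $u_1$ and $\theta$ decay like $t^{-\frac12+\operatorname{Re}\nu}$, and that $u_2$ decays like $t^{-\frac32+\operatorname{Re}\nu}$. Here $\nu=\sqrt{\frac14-B^2}$, and there is a logarithmic loss at $B^2=\frac14$. They proposed these estimates as a step towards nonlinear damping. The linear theory was extended to other shears and to channels in \cite{BCD,CN,EN}.

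For the nonlinear problem, Bedrossian and Masmoudi (\cite{BM}) proved damping of Gevrey perturbations in a homogeneous fluid. Under the Miles--Howard condition $B^2>\frac14$, Bedrossian, Bianchini, Coti Zelati and Dolce (\cite{BBCD}) proved that Gevrey perturbations of size $\varepsilon$ follow the linear rates up to times of order $\varepsilon^{-2}$; see also \cite{Z}. They expected that overturning and a secondary instability would then carry the solution to a fully nonlinear regime. They left the range $B^2\le\frac14$ open.

We show that the secondary instability can end in a singularity. For data in $H^\infty=\bigcap_mH^m(D)$, let $T^*$ be the lifespan of the smooth solution of (\ref{bou}).

\begin{thm}\label{thm1}
Let $0<B^2<\frac14$. For every $m\geq3$ and every small $\varepsilon>0$ there is $(u^0,\theta^0)\in H^\infty$, with $\nabla\cdot u^0=0$ and
\[
\|u^0\|_{H^m}+\|\theta^0\|_{H^m}\le\varepsilon,
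\]
such that $T^*\le\varepsilon^{-\frac{2}{1-2\nu}}|\log\varepsilon|^{C}$, where $C=C(B,m)$, and
\begin{equation}\label{crit}
\int_0^{T^*}\|\nabla\theta(t)\|_{L^\infty}\,dt=\infty .
\end{equation}
\end{thm}

In this range, therefore, the damping theorem of \cite{YL} has no nonlinear counterpart in any Sobolev space, and even global existence fails. This happens however weak the stratification is, although smooth solutions in a homogeneous fluid are global. The second result covers the remaining Richardson numbers in a weaker topology.

\begin{thm}\label{thm2}
Let $\frac14\le B^2<\infty$. For every $\varepsilon>0$ there is $(u^0,\theta^0)\in H^\infty$, with $\nabla\cdot u^0=0$ and
\[
\|u^0\|_{W^{1,\infty}\cap H^1}+\|\theta^0\|_{W^{1,\infty}\cap H^1}\le\varepsilon,
\]
such that $T^*<\infty$ and (\ref{crit}) holds.
\end{thm}

The local Richardson number of these data is uniformly close to $B^2$. So for $B^2>\frac14$ they satisfy the Miles--Howard condition at every point. We do not prove smallness in higher Sobolev norms when $B^2\ge\frac14$, and we do not treat the full Euler equations considered in \cite{YL}.

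We now relate these results to earlier work on singularities. Blow-up for the Boussinesq equations was proved by Chen and Hou (\cite{CH}) for smooth data with a boundary, and by Elgindi and Pasqualotto (\cite{EP}) for $C^{1,\alpha}$ data. C\'ordoba and Mart\'inez-Zoroa (\cite{CM}) introduced the method of building a singularity from layers, each of which amplifies the next. It was applied to the forced Boussinesq equations in \cite{CLM,AB}. OpenAI (\cite{OAI}) obtained unforced blow-up for the 3D Euler equations; see also \cite{ABC}. Unforced constructions have followed for the porous media equation (\cite{Dai}), axisymmetric Euler flows (\cite{BCH,axi}) and the 2D inhomogeneous Euler equations (\cite{inh}). A preprint on blow-up for the 2D inviscid Boussinesq equations, which we have not seen, is cited in \cite{axi}. We claim no priority for the mere existence of singular Boussinesq solutions. Our point is that they start arbitrarily close to a linearly damped shear flow. We know of no earlier result of this kind for stratified Couette flow.

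The general scheme of the proof comes from \cite{OAI}. One adds wave packets to exact solutions, chooses profiles whose derivative is almost one-signed, and finds the corrections from a boundary value problem in time for the particle displacement. In \cite{OAI} this problem is controlled by an upper bound on the pressure Hessian, as in the least action principle of Brenier (\cite{Br}). Compositions of area-preserving shears and a lower bound for an action are also used in \cite{inh}. Our amplitude equation is the classical one for short waves (\cite{CC,LH}).

Near Couette flow the time interval is very long and the pressure Hessian has the positive eigenvalue $B^2$, so such a bound does not give coercivity. Three ingredients deal with this. First, after adding a null Lagrangian, the action of Couette flow is coercive particle by particle, on intervals of any length, when $B^2<\frac14$. Second, a combination of the two linear modes $t^{-\frac12\pm\nu}$ with opposite signs overturns a thin layer and cancels its shear while preserving this coercivity. Third, an explicit cycle of three waves turns such a layer into a much stronger one.

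In Section 2 we give the Lagrangian formulation and define the action. Section 3 constructs the cycle along a single particle path. Section 4 realizes it by exact solutions and iterates. In Section 5 we produce the first overturned layer and prove the theorems.

\section{Preliminary}

We write $a^\perp=(-a_2,a_1)$, $a\times b=a^\perp\cdot b$ and $(a\otimes b)c=(b\cdot c)a$. If $\det F=1$, then $F^{-T}a^\perp=(Fa)^\perp$. The positive constants $C,c$ may change from line to line, and depend only on $B$ and on their subscripts. The parameters $P,\Lambda,T_*$ are always sufficiently large. A quantity is \emph{negligible} if it is $O(P^{-n})$ for every $n$.

\subsection{The Equations in Lagrangian Coordinates}

The usual local theory (\cite{ChN}) applies to (\ref{bou}), since $y\partial_x$ is skew and its commutators with derivatives have constant coefficients. Data in $H^\infty$ have a unique solution in $C([0,T^*);H^\infty)$, and $T^*<\infty$ implies (\ref{crit}). If data converge in $H^\infty$ and the limit has lifespan greater than $T$, then the solutions converge in $C([0,T];H^3)$.

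Let $\bar F(t)=I+te_1\otimes e_2$. The particle with label $a\in D$ has position and buoyancy
\[
X(t,a)=\bar F(t)a+Y(t,a),\qquad \Theta(a)=B^2a_2+\vartheta(a),
\]
where $Y\in C^2_tH^\infty$ and $\vartheta\in H^\infty$. We do not require $Y(0)=0$. Put $F=\nabla X$ and $g=\nabla\Theta$. The equations of motion say that $\det F=1$ and that $F^T(\ddot X-\Theta e_2)$ is a gradient. Let $\mathbb P$ be the Leray projection and $\mathbb Q=I-\mathbb P$. Since $a_2\nabla X_2+Y_2e_2$ is a gradient, the equations become $\mathcal R(X)=\mathcal C(X)=0$, where
\[
\mathcal R(X)=\mathbb P\big[F^T(\ddot Y-\vartheta e_2)+B^2Y_2e_2\big],\qquad
\mathcal C(X)=\tfrac12\mathbb Q\big[\adj(\bar F+F)Y\big].
\]
Here $\nabla\cdot\mathcal C(X)=\det F-1$. If the equations hold we call $X$ \emph{exact}. Then $X(t,\cdot)$ lifts to a proper local diffeomorphism of the plane, so it is a diffeomorphism, and
\begin{equation}\label{euler}
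u=(\dot Y-Y_2e_1)\circ X^{-1},\qquad \theta=(\vartheta-B^2Y_2)\circ X^{-1}
\end{equation}
solve (\ref{bou}). For any $X$ and $Z=Fw$, expanding and discarding gradients and divergence free fields gives
\begin{equation}\label{expand}
\begin{aligned}
\mathcal R(X+Z)&=\mathcal R(X)+\mathbb P\big[Lw+(\nabla Z)^T\ddot Z\big],\\
\mathcal C(X+Z)&=\mathcal C(X)+\mathbb Q\big[(\det F)w+\tfrac12\adj(\nabla Z)Z\big],
\end{aligned}
\end{equation}
where $Lw=F^T\partial_t^2(Fw)+(e_2\otimes g-\ddot F)^TFw$.

\subsection{Analytic Norms}

For functions on $[0,T]\times D$ we set
\[
\|f\|_{\varrho,i}=\sum_{I\in\mathbb N^2}\frac{\varrho^{|I|}}{I!}\|\partial_a^If\|_{C^i([0,T];H^2)} .
\]
These are algebra norms up to a constant, $\mathbb P$ and $\mathbb Q$ are bounded for them, and $\|\nabla f\|_{\varrho',i}\le C(\varrho-\varrho')^{-1}\|f\|_{\varrho,i}$ for $\varrho'<\varrho$.

Our wave profiles are the odd trigonometric polynomials $f_n$ with $f_n'(\varphi)=\frac2n\sum_{j=1}^n(1-\frac j{n+1})\cos j\varphi$. By the positivity of the Fej\'er kernel,
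\begin{equation}\label{fejer}
f_n'(0)=1,\qquad -1/n\le f_n'\le1 .
\end{equation}

\subsection{Particle Paths and the Action}

Fix $g\in\mathbb R^2$. A \emph{path} is a $C^2$ map $F:[t_0,T]\to SL_2(\mathbb R)$, where $t_0\geq 0$. Put
\[
M=\dot FF^{-1},\qquad H=(e_2\otimes g-\ddot F)F^{-1}.
\]
For a particle of an exact solution these are the total velocity gradient and the Hessian of the total pressure. For $\zeta\in H^1_0(t_0,T;\mathbb R^2)$ define the action
\begin{equation}\label{action}
Q[\zeta]=\int_{t_0}^T\Big(|\dot\zeta|^2-H\zeta\cdot\zeta+\frac{\zeta\times(\dot\zeta-M\zeta)}{2\det F}\Big)dt .
\end{equation}
We also use this definition when only $\det F\ge\frac12$. If $\zeta=Fw$, the last term equals $\frac12w\times\dot w$. Let $\cc(F)$ be the infimum of $Q[\zeta]/\int|\dot\zeta|^2$. It does not decrease when the interval is shortened.

For Couette flow, $F=\bar F$ and $g=B^2e_2$, so $M=e_1\otimes e_2$ and $H=B^2e_2\otimes e_2$. An integration by parts gives
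\begin{equation}\label{Qbar}
\bar Q[\zeta]=\int\Big(\dot\zeta_1-\frac{\zeta_2}2\Big)^2+\dot\zeta_2^2+\Big(\frac14-B^2\Big)\zeta_2^2\ \ge\ \int\frac12|\dot\zeta|^2-B^2\zeta_2^2 .
\end{equation}
When $B^2<\frac14$, the first expression is at least $c\int(|\dot\zeta|^2+\zeta_2^2)$.

Given a vector $\tau\ne0$, let $v=F\tau$. The \emph{amplitude equation} is
\begin{equation}\label{amp}
\mathcal Ak:=\frac d{dt}\big(|v|^2\dot k\big)+(g\cdot\tau)v_2k=0 .
\end{equation}

\begin{lem}\label{shear}
If $\mathcal Ak=0$, then $F'=F+k\,v\otimes\tau^\perp$ is a path, $F'\tau=v$, and the action of $F'$ is
\[
Q'[\zeta]=Q[\zeta]+\int\sg[k]\,\frac{(v^\perp\cdot\zeta)^2}{|v|^2}\,dt,
\qquad \sg[k]=(g\cdot\tau)kv_1+\dot k\Big(2v\times\dot v+\frac{|v|^2}2\Big).
\]
\end{lem}

\begin{proof}
We have $F'=F(I+k\tau\otimes\tau^\perp)$ and $F'^{-T}\tau^\perp=v^\perp$. Since $\ddot v+Hv=(g\cdot\tau)e_2$, it follows that
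\[
M'=M+\dot k\,v\otimes v^\perp,\qquad H'=H-\big(\ddot kv+2\dot k\dot v+(g\cdot\tau)ke_2\big)\otimes v^\perp .
\]
The vector in parentheses is orthogonal to $v$ by (\ref{amp}). Its scalar product with $v^\perp$ is $2\dot k\,v\times\dot v+(g\cdot\tau)kv_1$. Now substitute in (\ref{action}).
\end{proof}

We say that $F'$ is obtained by \emph{adding the wave} $(\tau,k)$.

\begin{lem}\label{scalar}
Suppose that $T,\|F\|_{C^1},|g|,|\tau|,|\tau|^{-1}\le P$ and $\cc(F)\ge1/P$. Let $t_0+1/P\le t_1\le T$.

(i) If $\beta(t_0)=0$ and $t_1\le t\le T$, then
\[
\|\beta\|_{C^2[t_0,t]}\le P^C\big(|\beta(t)|+\|\mathcal A\beta\|_{C[t_0,t]}\big).
\]
Hence (\ref{amp}) has a solution $\alpha$ with $\alpha(t_0)=0$ and $\alpha>0$ on $[t_1,T]$. We call it \emph{principal} and put $E(t)=\alpha(\max(t,t_1))$.

(ii) If $\beta(t_0)=\beta(T)=0$ and $|\mathcal A\beta|\le E$, then $|\beta|+|\dot\beta|+|\ddot\beta|\le P^CE$.

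(iii) If $v$ is changed by at most $\eta\le P^{-C}$ in $C^1$, the new equation has a solution $\tilde\alpha$ with the same boundary values as $\alpha$, and $|\partial_t^i(\tilde\alpha-\alpha)|\le P^C\eta E$ for $i\le2$.
\end{lem}

\begin{proof}
For (i), subtract a linear function so that $\beta(t)=0$. Then $-\int_{t_0}^t\beta\mathcal A\beta=Q[\beta v]$, with $\beta$ extended by zero. Coercivity bounds $\beta$ in $H^1$, and the equation bounds it in $C^2$. For (ii), the Wronskian identity and (i) give, for $t\ge t_1$,
\[
|v|^2\alpha^2\frac d{dt}\frac\beta\alpha=\int_{t_0}^t\alpha\,\mathcal A\beta=O\big(P^C\alpha(t)^2\big).
\]
Integrating from $T$ gives $|\beta|\le P^C\alpha$ on $[t_1,T]$, and (i) gives the rest. Part (iii) follows from (i) and (ii) by a Neumann series.
\end{proof}

\section{Amplification along a particle path}

A path $F$ on $[t_0,T]$ together with a vector $\tau$ is called a \emph{$(P,b)$-state} if there are $t_*,h,s>0$ with the following properties.

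\begin{itemize}
\item[(a)] $g\cdot\tau=1$, $T=t_*+2h$, $t_*-h\ge t_0+1/P$, $\cc(F)\ge1/P$, and
\[
T,\ \|F\|_{C^1},\ |g|,\ |\tau|,\ |\tau_2|^{-1},\ h^{-1},\ s^{-1}\le P .
\]
\item[(b)] $s\le b^{10}$, $sh\le b^{10}$ and $0<b\le(\log P)^{-3}$.
\item[(c)] With $t=t_*+hr$, $\ell=sh^2/2$ and $\sigma(r)=b+r^2$,
\begin{equation}\label{normal}
\Big\|\frac{v_1}\ell-\sigma\Big\|_{C^1_r[-1,2]}+\Big\|\frac{v_2}{\ell s}-(\sigma-1)\Big\|_{C^1_r[-1,2]}\le b^{10}.
\end{equation}
\end{itemize}
We call $[t_*-h,T]$ the \emph{window}. A state describes an overturned layer of small slope $s$ whose shear vanishes near $t_*$. The buoyancy gradient $F^{-T}g$ has scalar product $1$ with $v$, so
\begin{equation}\label{large}
|F^{-T}g|(t_*)\ge|v(t_*)|^{-1}\ge h^{-2}.
\end{equation}

\begin{lem}\label{riccati}
In a $(P,b)$-state, let $\alpha$ be principal and $\gamma=h|v|^2\dot\alpha/(\ell^2\alpha)$. For $-\sqrt b\le r\le2$,
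\begin{equation}\label{gamma}
\gamma=\sigma\big(\sqrt{2-b}-r\big)+O(b^9),\qquad \sg[\alpha]>0 .
\end{equation}
Moreover $\|\alpha\|_{C^2[t_0,t_*-\sqrt bh]}\le e^{-c/\sqrt b}\alpha(t)$ for $t_*\le t\le T$.
\end{lem}

\begin{proof}
Put $\tilde\sigma=|v|/\ell=\sigma+O(b^{10})$. With primes denoting $d/dr$,
\[
\alpha'/\alpha=\gamma/\tilde\sigma^2,\qquad \gamma'=2(1-\sigma)-\gamma^2/\tilde\sigma^2+O(b^{10}).
\]
On $[-4\sqrt b,0]$ this gives $1-4\gamma^2/b^2\le\gamma'\le3-\gamma^2/(18b)^2$. If $\gamma\le-b/4$ throughout $[-4\sqrt b,-3\sqrt b]$, then $\alpha$ decreases there by a factor $e^{-c/\sqrt b}$. This contradicts Lemma \ref{scalar}(i), by (b). So $\gamma>-b/4$ somewhere in that interval, and the two inequalities give $0\le\gamma\le Cb$ at $r=-2\sqrt b$. After that $\gamma$ stays nonnegative up to $r=\frac12$.

The function $\bar\gamma=\sigma(\sqrt{2-b}-r)$ solves $\bar\gamma'=2(1-\sigma)-\bar\gamma^2/\sigma^2$ exactly. Thus $d=\gamma-\bar\gamma$ satisfies
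\[
d'=-(\gamma+\bar\gamma)\tilde\sigma^{-2}d+O(b^9).
\]
The coefficient $(\gamma+\bar\gamma)\tilde\sigma^{-2}$ is nonnegative on $[-2\sqrt b,\frac12]$ and at least $c/b$ on $[-2\sqrt b,-\sqrt b]$. Hence $d=O(b^9)$ on $[-\sqrt b,\frac12]$. Gronwall's inequality extends this to $[\frac12,2]$, where $\sigma\ge\frac14$.

In particular $\alpha'/\alpha\ge c/b$ on $[-\sqrt b,0]$, and Lemma \ref{scalar}(i) gives the last assertion. Finally, $\dot\alpha/\alpha=O(1/(bh))$, $v\times\dot v=O(\ell^2s/h)$ and $|v|^2\dot\alpha/\alpha=O(\ell^2/h)$. Therefore
\[
\sg[\alpha]=\alpha\ell\big(\sigma+O(b^{10}+s^2/b+sh)\big)>0 .
\]
\end{proof}

The next lemma says that a large wave creates a new state at a time when it stops growing.

\begin{lem}\label{stop}
Let $F$ be a path, $g\cdot\tau=1$, and let $\alpha$ solve (\ref{amp}). Suppose that
\[
\alpha(t_*)=1,\qquad\dot\alpha(t_*)=0,\qquad v(t_*)=\ell_*(1,s),
\]
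that $\|F\|_{C^1},|g|,|\tau|\le P$, and that $\ell_*,s,t_*-t_0,T-t_*\ge1/P$. Let $b$ be small with $s\le b^{10}$, and let $h=P^{-C_1}$ with any sufficiently large constant $C_1$. Then there are $\kappa>0$ and $0<\eta\le P^{-11}$, with $\kappa,\eta^{-1}\le P^Ch^{-2}$, such that
\[
F'=F+\kappa\alpha\,v\otimes\tau^\perp,\qquad\tau'=\tau-\eta g^\perp
\]
satisfy (\ref{normal}) with $\frac12b^{10}$ on the right.
\end{lem}

\begin{proof}
Since $v\times Fg^\perp=1$, we can write $Fg^\perp=\varpi v+e(t)$ with a constant $\varpi=O(P^C)$ and $e(t_*)=(0,1/\ell_*)$. Put
\[
\ell=\frac{sh^2}2,\qquad\kappa=\frac1{\ell\ell_*s},\qquad\frac1\eta=\kappa\Big(1+\frac{b\ell}{\ell_*}\Big)+\varpi .
\]
Then $\eta\kappa=1+O(P^Ch^2)$ and
\[
F'\tau'=\eta\kappa\Big[\Big(1-\alpha+\frac{b\ell}{\ell_*}\Big)v-\frac e\kappa\Big].
\]
Integrating (\ref{amp}) from $t_*$ gives $1-\alpha=\frac\ell{\ell_*}(r^2+O(s^2+P^Ch))$ in $C^1_r$. In the same norm $v$ and $e$ are constant up to $O(P^Ch)$, and $e(t_*)/\kappa=(0,\ell s)$. So the error in (\ref{normal}) is $O(s^2+P^Ch)$.
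\end{proof}

By itself this only halves the slope, which is not enough for the iteration. We therefore add a second wave, which rotates $v$ until it is almost horizontal, and then repeat the direction of the first.

\begin{prop}\label{cycle}
Let $N\ge1$, and let $(F_0,\tau)$ be a $(P,b)$-state with $b\le(\log P)^{-4}$ and $P\ge P(N)$. There are $T'<T$ and three waves $(\tau^{(j)},k_j)$, whose successive addition gives paths $F_1,F_2,F_3$ on $[t_0,T']$, and a vector $\tau^{(4)}$, such that:

(i) $g\cdot\tau^{(j)}=1$ and $|\tau^{(j)}-\tau|\le P^{-10}$ for $j\le4$. For $j\le3$, $k_j(t_0)=0$ and the negative part of $\sg[k_j]$ is negligible. In particular $\cc(F_j)\ge1/(2P)$.

(ii) $\|k_j\|_{C^2[t_0,t_*-h]}\le e^{-c/\sqrt b}$. On $[t_0,T']$ we have $\|k_1\|_{C^2}+\|k_2\|_{C^2}\le P^C$ with $C$ independent of $N$, and $\|k_3\|_{C^2}\le P^{C_N}$.

(iii) $(F_3,\tau^{(4)})$ is a $(P^{C_N},P^{-N})$-state, with at most half the permitted error in (\ref{normal}). Its window lies in $(t_*,T)$ and has length at most $1/P$.
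\end{prop}

\begin{proof}
\emph{The first wave.} Let $v=F_0\tau$, and let $\alpha$ be principal. By (\ref{gamma}), $\dot\alpha$ vanishes at a time $t^\sharp$ with $r=\sqrt{2-b}+O(b^9)$. Normalize $\alpha(t^\sharp)=1$. At this time $\sigma=2+O(b^9)$, so $v(t^\sharp)=\ell_*(1,s_1)$ with $s/3\le s_1\le s$. Lemma \ref{stop}, with a power of $P$ in place of $P$, gives $h_1$, a wave $(\tau^{(1)},k_1)=(\tau,\kappa\alpha)$, and $\tau^{(2)}=\tau-\eta g^\perp$. By Lemmas \ref{shear} and \ref{riccati}, $k_1$ has the stated properties, and $(F_1,\tau^{(2)})$ is a $(P^C,b)$-state with parameters $t^\sharp,h_1,s_1$. Below, the constant in $O(P^Ch_1^n)$ does not depend on $h_1$, and we take $h_1$ to be a sufficiently high fixed power of $1/P$.

\emph{The second wave.} Let $\hat v,\hat\alpha,\hat\gamma$ and $\ell_1=s_1h_1^2/2$ belong to the new state, and now put $r=(t-t^\sharp)/h_1$. Let $I$ be the interval $-\sqrt b\le r\le2b$ and $t^\flat$ its left end. We discard the times after $I$. For $k_2=\lambda\hat\alpha/\eta$, the identities $F_1\tau=v$ and $\tau^{(2)}\times\tau=\eta$ give
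\[
\tilde v:=F_2\tau=v+\lambda\hat\alpha\hat v .
\]
On $I$ we have $v=\ell_*(1,s_1)+O(P^Ch_1)$. Put $s_2=P^{-10N}$. For a time $t_c$ with $r_c\in[0,b]$, choose $\lambda$ so that $\tilde v_2(t_c)=s_2\tilde v_1(t_c)$. By (\ref{normal}),
\[
\lambda\hat\alpha(t_c)=\frac{\ell_*}{\ell_1}(1+O(b))>0 .
\]
By Lemma \ref{riccati}, $k_2$ has the stated properties, $\tilde v-v$ is negligible in $C^1[t_0,t^\flat]$, and $\hat\alpha\le C\hat\alpha(t_c)$ on $I$. Hence on $I$
\begin{equation}\label{vt}
\tilde v_1=\ell_*(1+O(b)),\quad\tilde v_2=O(\ell_*s_1),\quad
\tilde v\times\dot{\tilde v}=O\Big(\frac{\ell_*^2s_1}{bh_1}\Big).
\end{equation}

Let $\tilde\alpha$ solve the amplitude equation for $\tilde v$ with $\tilde\alpha(t_0)=0$ and $\tilde\alpha(t^\flat)=\alpha(t^\flat)$. By Lemma \ref{scalar}(iii), on $[t_0,t^\flat]$ the difference $\tilde\alpha-\alpha$ and its first two derivatives are negligible multiples of $E$. Put $W=|v|^2\dot\alpha$, and define $\hat W,\tilde W$ likewise. Since $W(t^\sharp)=0$, integrating the equations over $I$ gives
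\begin{equation}\label{at}
\alpha,\ \tilde\alpha=1+O(P^Ch_1^2),\qquad\dot{\tilde\alpha}=O(s_1h_1/\ell_*).
\end{equation}
We have $\dot W=-v_2\alpha$, $\dot{\tilde W}=-\tilde v_2\tilde\alpha$ and $\dot{\hat W}=-\hat v_2\hat\alpha$, and $\lambda\hat W(t^\flat)$ is negligible. Therefore
\[
\tilde W(t_c)=-\int_{t^\sharp}^{t_c}v_2\,dt+\lambda\hat W(t_c)+O(P^Ch_1^3).
\]
Here $\hat W=\hat\alpha\ell_1^2\hat\gamma/h_1$, and $\hat\gamma(r_c)=\sqrt2\,b+O(b^2)$ by (\ref{gamma}). Thus
\[
\tilde W(t_c)=\ell_*s_1h_1\Big(\frac b{\sqrt2}-r_c+O(b^2)\Big).
\]
This is continuous in $r_c$, positive at $0$ and negative at $b$. Fix $r_c$ so that $\dot{\tilde\alpha}(t_c)=0$.

\emph{The third wave.} On $I$, (\ref{vt}) and (\ref{at}) give
\[
\sg[\tilde\alpha]=\ell_*\big(1+O(b+s_1^2/b+s_1h_1)\big)>0 .
\]
Before $t^\flat$, $\sg[\tilde\alpha]$ differs negligibly from $\sg[\alpha]$. Apply Lemma \ref{stop} to $F_2$, $\tau$ and $\tilde\alpha/\tilde\alpha(t_c)$ at time $t_c$, with slope $s_2$ and with $P^{-N}$ in place of $b$. It gives a wave with $\tau^{(3)}=\tau$ and $k_3$ a positive multiple of $\tilde\alpha$, together with $\tau^{(4)}$ and the new window. Since $e^{-c/\sqrt b}$ is negligible, the factor $\kappa\le P^{C_N}$ does not affect (i) or the first bound in (ii).
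\end{proof}

\section{Solutions by a boundary value problem in time}

Fix $t_0\ge0$. For Theorem \ref{thm1} we take $t_0=0$; the case $t_0>0$ is needed only for Theorem \ref{thm2}. For $X$ defined on $[0,T]$, let $\cc(X)$ be the infimum over $a$ of $\cc(F(\cdot,a))$ on $[t_0,T]$. We say that $X$ is \emph{admissible of size $\Lambda$} if $\det F\ge\frac12$,
\[
T,\ \|Y\|_{1/\Lambda,2},\ \|\vartheta\|_{1/\Lambda,0}\le\Lambda,\qquad T-t_0,\ \cc(X)\ge1/\Lambda,
\]
and, in case $t_0>0$,
\begin{equation}\label{history}
t_0+\sup_a\big(\|F(\cdot,a)\|_{C^2[0,t_0]}+|g(a)|\big)\le(\log\Lambda)^{1/5}.
\end{equation}
This property persists when $\Lambda$ is increased. By (\ref{action}), a change of $F$ by $\eta\le\Lambda^{-C}$ in $C^2_tL^\infty$ changes $\cc(X)$ by at most $\Lambda^C\eta$.

\subsection{The linearized and the nonlinear problem}

\begin{lem}\label{linear}
Let $X$ be admissible of size $\Lambda$. Let $\Pi$ be either $\mathbb P$ or the pointwise orthogonal projection onto a constant vector. For $\varrho\le\Lambda^{-C}$, the problem
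\[
\Pi Lw=\Pi f\ \text{ on }[0,T],\qquad w=\Pi w,\qquad w(t_0)=w(T)=0
\]
has a unique solution, and $\|w\|_{\varrho,2}\le\Lambda^C\|f\|_{\varrho,0}$. The same holds if $F$ is changed by at most $\Lambda^{-C}$ in $\|\cdot\|_{\varrho,2}$.
\end{lem}

\begin{proof}
If $w=\Pi w$, the Fourier transforms of $w$ and $\dot w$ are multiples of the same real vector at each frequency. So $\int_Dw\times\dot w\,da=0$, and
\[
-\int_{t_0}^T\!\!\int_DLw\cdot w=\int_DQ[Fw]\,da\ge\Lambda^{-C}\|w\|^2_{H^1(t_0,T;L^2)} .
\]
The Lax--Milgram lemma gives a unique solution on $[t_0,T]$. The leading coefficient $\Pi F^TF\Pi$ is invertible on the range of $\Pi$, so the equation is an ODE in $L^2$ with bounded coefficients. We continue the solution to $[0,t_0]$. By (\ref{history}) and Gronwall's inequality this costs a factor $\Lambda^C$. Thus $\|w\|_{C^2L^2}\le\Lambda^C\|f\|_{C^0L^2}$. Difference quotients show that $w$ is smooth in $a$ and give the same bound in $H^2$.

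Apply the $H^2$ bound to $\partial_a^Iw$, multiply by $\varrho^{|I|}/I!$, and sum over $|I|\le n$. In each commutator at least one derivative falls on a coefficient. So the commutators contribute at most $\varrho\Lambda^C$ times the left side, and are absorbed. Now let $n\to\infty$. The last assertion follows by a Neumann series.
\end{proof}

\begin{lem}\label{newton}
There is $C_0$ with the following property. If $X$ is admissible of size $\Lambda$ and
\[
e_0:=\|\mathcal R(X)\|_{\Lambda^{-2},0}+\|\mathcal C(X)\|_{\Lambda^{-2},2}\le\Lambda^{-2C_0},
\]
then there is an exact admissible $X'$ of size $\Lambda^{C_0}$, with the same $\vartheta$, such that $\|X'-X\|_{\Lambda^{-C_0},2}\le\Lambda^{C_0}e_0$ and $\cc(X')\ge\frac9{10}\cc(X)$.
\end{lem}

\begin{proof}
We use Newton's method with radii $\varrho_n=\frac12(1+2^{-n})\Lambda^{-C}$, starting from $X_0=X$. Let $E_n$ be the sum of the two residual norms of $X_n$ at radius $\varrho_n$. By Lemma \ref{linear} there is a divergence free $w'$ such that $w=w'-\mathcal C(X_n)$ solves $\mathbb PL_nw=-\mathcal R(X_n)$. Put $Z=F_nw$ and $X_{n+1}=X_n+Z$. By (\ref{expand}),
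\[
\mathcal R(X_{n+1})=\mathbb P\big[(\nabla Z)^T\ddot Z\big],\qquad
\mathcal C(X_{n+1})=\mathbb Q\big[(\nabla\cdot\mathcal C(X_n))w+\tfrac12\adj(\nabla Z)Z\big].
\]
Hence $\|Z\|_{\varrho_n,2}+\|\nabla Z\|_{\varrho_{n+1},2}\le\Lambda^C2^nE_n$ and $E_{n+1}\le\Lambda^C2^nE_n^2$. For large $C_0$, induction gives $E_n\le4^{-n}e_0$, and $F_n$ stays in the neighborhood allowed by Lemma \ref{linear}. The limit has the stated properties.
\end{proof}

\subsection{Wave packets}

We now add a wave to the \emph{central path} $F(\cdot,0)$ of an exact solution. Write $\Lambda^+=\exp((\log\Lambda)^3)$.

\begin{prop}\label{packet}
Let $m\ge3$, and let $X$ be exact and admissible of size $\Lambda\ge\Lambda(m)$. Let $|\tau|,|\tau_2|^{-1}\le\Lambda$. Let $k$ solve (\ref{amp}) on $[0,T]$ for the central path, and put $K=k\,v\otimes\tau^\perp$. Assume
\[
\|k\|_{C^2}\le\Lambda,\qquad\sg[k]\ge-\frac{\cc(X)}{4T^2}\ \text{ on }[t_0,T],
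\]
and, if $t_0>0$, that $\|K\|_{C^2[0,t_0]}\le(\log\Lambda)^{1/5}$. Then there is an exact admissible $X+Z$ of size $\Lambda^+$, with the same $\vartheta$ and $\cc(X+Z)\ge\frac12\cc(X)$, such that:

(i) $\|\nabla Z(\cdot,0)-K\|_{C^2[0,T]}\le1/\Lambda$.

(ii) For $i=0,1$, $\|\partial_t^iZ(0)\|_{W^{1,\infty}\cap H^1}\le C|\partial_t^iK(0)|+1/\Lambda$.

(iii) If $k(t_0)=0$ and $|k(t_0+1/\Lambda)|\le1/\Lambda^+$, then $\|Z(0)\|_{H^m}+\|\dot Z(0)\|_{H^m}\le1/\Lambda$.
\end{prop}

\begin{proof}
\emph{Step 1: the leading term.} Lemma \ref{scalar} applies at every label with $P=\Lambda^C$. Its bounds extend to $[0,t_0]$ by (\ref{history}). Let $k(t,a)$ solve (\ref{amp}) at the label $a$, with the values $k(t_0)$ and $k(T)$ at $t_0$ and $T$. The corresponding $K(\cdot,a)\in C^2_t$ and $\sg(\cdot,a)$ are bounded and Lipschitz in $a$, with constant $\Lambda^C$. Take an integer $n\approx\Lambda^{C_1}$, with $C_1$ large, and put
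\[
f=f_n,\qquad\chi(a)=\exp\big(-n(1-\cos a_1+a_2^2)\big).
\]
Then $\|\chi\|_{L^2}+\sup|a|\chi\le Cn^{-1/2}$. By (\ref{fejer}) we can arrange that
\begin{equation}\label{lead}
\begin{gathered}
\chi\|K(\cdot,a)-K\|_{C^2}\le\Lambda^{-9},\qquad\|\chi K\|_{C^2_tL^2}\le\Lambda^{-9},\\
\chi f'\sg(t,a)\ge-\frac{\cc(X)}{4T^2}-\Lambda^{-9}\quad(t\ge t_0).
\end{gathered}
\end{equation}
Choose $\delta$ within a factor two of $\exp(-(\log\Lambda)^2)$ with $\tau_2/\delta\in\mathbb Z$. Then the phase $\varphi=\tau^\perp\cdot a/\delta$ is well defined modulo $2\pi$ on $D$.

\emph{Step 2: the expansion.} Treat $\varphi$ as an independent variable. We seek $w=\sum_{j=1}^J\delta^jw_j(t,a,\varphi)$, and put $Z_j=Fw_j$. The coefficients of $\delta^j$ in the two brackets of (\ref{expand}) are
\begin{align*}
\mathbf m_j&=Lw_j+\sum_{i+l=j}(\nabla Z_i)^T\ddot Z_l+\tau^\perp\sum_{i+l=j+1}\partial_\varphi Z_i\cdot\ddot Z_l,\\
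\mathbf c_j&=w_j+\frac12\sum_{i+l=j}\adj(\nabla Z_i)Z_l-\frac\tau2\sum_{i+l=j+1}\partial_\varphi Z_i\times Z_l .
\end{align*}
Let a bar denote the mean in $\varphi$ and a tilde the rest. For $j\le J$ we require
\begin{gather}
\mathbb P\bar{\mathbf m}_j=0,\qquad\mathbb Q\bar{\mathbf c}_j=0,\label{mean}\\
\tilde{\mathbf m}_j=\nabla\pi_j+\tau^\perp\partial_\varphi\pi_{j+1},\qquad
\tilde{\mathbf c}_j=\nabla^\perp\phi_j-\tau\,\partial_\varphi\phi_{j+1},\label{osc}
\end{gather}
where $\pi_j,\phi_j$ have mean zero and $\pi_1=\phi_1=0$. For $j=1$ take $w_1=\chi\,k(t,a)f(\varphi)\tau$. This works because $\tau\cdot L(\beta\tau)=\mathcal A\beta$ and $f,ff'$ have mean zero. For $j\ge2$ we proceed in the following order.

\begin{enumerate}
\item The $\tau^\perp$ component of the second equation in (\ref{osc}) determines $\tau^\perp\cdot\tilde w_j$.
\item The $\tau$ component of the first equation is an inhomogeneous amplitude equation for $\tau\cdot\tilde w_j$. We solve it by Lemma \ref{linear}, with zero values at $t_0$ and $T$.
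\item The means of the sums over $i+l=j+1$ involve only $\tilde Z_i$ and $\tilde Z_l$, which are now known. So (\ref{mean}) determines $\mathbb Q\bar w_j$, and then $\mathbb P\bar w_j$ by Lemma \ref{linear}.
\item The remaining components of (\ref{osc}) determine $\pi_{j+1}$ and $\phi_{j+1}$.
\end{enumerate}

No time derivative is lost: $w_j,\phi_j$ are $C^2$ in $t$ and $\pi_j$ is continuous. All are trigonometric polynomials in $\varphi$ of degree at most $Jn$. Their coefficients have norm at most $\Lambda^{C_J}$ at radius $\Lambda^{-C_J}$.

Now substitute $\varphi=\tau^\perp\cdot a/\delta$. By (\ref{osc}), $\sum_{j\le J}\delta^j\tilde{\mathbf m}_j$ is a gradient up to $\delta^{J+1}\nabla\pi_{J+1}$, and $\sum_{j\le J}\delta^j\tilde{\mathbf c}_j$ is divergence free up to $\delta^{J+1}\nabla^\perp\phi_{J+1}$. So for fixed $J$ and large $\Lambda$, the residuals of $X+Fw$ have norm at most $\delta^{J-4}$ at radius $\delta^4$. Also
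\begin{equation}\label{grad}
\nabla(Fw)=\chi f'K(t,a)+O(\delta\Lambda^{C_J})\quad\text{in }C^2_t(L^2\cap L^\infty).
\end{equation}
Lemma \ref{shear} at each label and (\ref{lead}) give $\cc(X+Fw)\ge\frac23\cc(X)$. Hence $X+Fw$ is admissible of size $\delta^{-4}$. For $J=J(m)$ large, Lemma \ref{newton} makes it exact by a correction smaller than $\delta$ in $C^2_tH^m$. The new size is $\delta^{-4C_0}\le\Lambda^+$. Parts (i) and (ii) follow from (\ref{lead}) and (\ref{grad}).

\emph{Step 3: proof of (iii).} We may assume $k\not\equiv0$. Put $t_1=t_0+1/\Lambda$ and $E(t,a)=|k(\max(t,t_1),a)|$. Differentiate (\ref{amp}) in $a$ and use Lemma \ref{scalar}(ii) inductively. This gives $|\partial_t^i\partial_a^Ik|\le\Lambda^{C_I}E$ for $i\le2$. We claim that
\begin{equation}\label{weighted}
|\partial_t^i\partial_{a,\varphi}^I\tilde w_j|\le\Lambda^{C_{J,I}}\chi^{1/2}E,\qquad i\le2,
\end{equation}
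with the same bounds for $\phi_{j+1}$ and, when $i=0$, for $\pi_{j+1}$. This is true for $j=1$. Each term in the oscillating part of a product contains an oscillating factor, and its other factors are bounded by powers of $\Lambda$. Operations 1 and 4 are local in $(t,a)$. Operation 2 preserves the bound by Lemma \ref{scalar}(ii), again after differentiating in $a$. This proves the claim.

The function $\log E(0,\cdot)$ is $\Lambda^C$-Lipschitz, so $E(0,a)\le3/\Lambda^+$ for $|a|\le\Lambda^{-C}$. Outside this ball $E\le\Lambda^C$, and $\chi^{1/2}$ has $L^2$ norm at most $e^{-\Lambda}$ if $C_1$ is large. By (\ref{weighted}), the oscillating terms contribute at most $\delta^{-m}\Lambda^{C_m}/\Lambda^+$ to the norms in (iii). Since $\bar w_1=0$, the means contribute at most $\delta^2\Lambda^{C_m}$. Both are $o(1/\Lambda)$.
\end{proof}

\subsection{The iteration}

\begin{prop}\label{cascade}
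Let $m\ge3$, and let $X$ be exact and admissible of size $P\ge P(m)$, with $\|\nabla Y(0)\|_{L^\infty}\le\frac14$. Suppose that its central path on $[t_0,T]$, with some $\tau$, is a $(P,b)$-state with $b\le(\log P)^{-120}$. Then there is a pair in $H^\infty$, within $1/P$ of $(Y,\dot Y)(0)$ in $H^m$, for which the data given by (\ref{euler}) have lifespan $T^*\le T$.
\end{prop}

\begin{proof}
Apply Proposition \ref{cycle} with $N=1$, and restrict $X$ to $[0,T']$. Put
\[
\Lambda_1=\exp((\log P)^2),\quad\Lambda_{j+1}=\Lambda_j^+,\quad P'=\Lambda_4=\exp((\log P)^{54}).
\]
We add the three waves by Proposition \ref{packet} with $\Lambda=\Lambda_1,\Lambda_2,\Lambda_3$. Suppose that before step $j$ the central path differs negligibly from $F_{j-1}$ in $C^1[t_0,T']$. Lemma \ref{scalar}(iii) gives an amplitude for this path with the boundary values of $k_j$. It differs negligibly from $k_j$ in $C^2$, so the negative part of $\sg$ is negligible. Its $C^2$ norm on $[t_0,t_*-h]$ is at most $\exp(-c(\log P)^{60})$. By (\ref{history}) the same holds on $[0,t_0]$, with a smaller $c$. Thus all hypotheses of Proposition \ref{packet} hold, including those of (iii). By (i), the new central path differs negligibly from $F_j$.

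After three steps we have an exact admissible solution of size $P'$. Its central path is a $(P',1/P)$-state with $h\le1/P$, and $1/P\le(\log P')^{-120}$. The pair $(Y,\dot Y)(0)$ has changed by at most $3/\Lambda_1$ in $H^m$.

We can therefore repeat the construction. We obtain $P_q\to\infty$ and exact solutions $X_q$ on intervals $[0,T_q]\subset[0,T]$. At stage $q$ we use a Sobolev index $m_q\ge m$, tending to infinity so slowly that $P_q$ exceeds the required threshold. Then $(Y_q,\dot Y_q)(0)$ converges in $H^\infty$ and stays within $1/P$ of its first value in $H^m$. Since $\|\nabla Y_q(0)\|_{L^\infty}\le\frac12$, the data (\ref{euler}) also converge in $H^\infty$.

If the limit had lifespan greater than $T$, the solutions $(u_q,\theta_q)$ would be bounded in $C([0,T];H^3)$ for large $q$. But by (\ref{large}), $\sup_{t\le T_q}\|\nabla\theta_q(t)\|_{L^\infty}\to\infty$.
\end{proof}

\section{Blow-up near Couette flow}

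It remains to reach a state from small data.

\subsection{The overturning wave}\label{kelvin}

For Couette flow and $\tau=e_2$ we have $v=(t,1)$, and (\ref{amp}) becomes
\begin{equation}\label{kel}
\frac d{dt}\big((1+t^2)\dot k\big)+B^2k=0 .
\end{equation}
Given $1\ll A\le T_*^{1/2}$, let $k$ be the solution with
\[
k(T_*)=A/T_*,\qquad\dot k(T_*)=-1/T_*^2 .
\]
Put $G=tk$ and
\[
b=A^{-1/30},\quad s=\frac1{T_*},\quad h^2=\frac{2T_*^2}{B^2A},\quad T=T_*+2h,\quad\xi=\frac{A-1+b}{T_*}.
\]
The path $F^K=\bar F(I+k\,e_2\otimes e_2^\perp)$ maps $(1,\xi)$ to
\begin{equation}\label{v0}
v^0=(1+\xi t-G,\ \xi-k).
\end{equation}
We have $v_1^0(T_*)=b$, $\dot v^0_1(T_*)=b/T_*$ and $v_2^0=(v_1^0-1)/t$. Equation (\ref{kel}) reads $t\ddot G=-B^2k-\ddot k$, so $h^2\ddot v_1^0=2+O(A^{-1/2})$ for $|t-T_*|\le2h$. Hence, with $t_*=T_*$,
\begin{equation}\label{kstate}
(v_1^0,v_2^0/s)=(\sigma,\sigma-1)+O(A^{-1/2})\ \text{ in }C^1_r,\qquad\frac1{B^2\xi}=\frac{sh^2}2\big(1+O(A^{-1})\big).
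\end{equation}
Since $b^{10}=A^{-1/3}$, the vector $v^0/(B^2\xi)$ satisfies (\ref{normal}) with error $o(b^{10})$. Also $s,sh\le b^{10}$.

\subsection{The case $0<B^2<\frac14$}

Take $t_0=0$, $A=(\log T_*)^{4000}$, $\mu=\frac12-\nu\in(0,\frac12)$ and $\epsilon=T_*^{-\mu}$. Fix a large integer $J=J(B,m)$. In this subsection $\lesssim$ and $O(\cdot)$ allow a power of $\log T_*$ depending on $B$ and $m$. We write $\langle t\rangle=\sqrt{1+t^2}$.

\emph{Step 1: the sign.} Equation (\ref{kel}) has solutions $k_\pm=t^{-\frac12\pm\nu}(1+O(t^{-2}))$, and these expansions can be differentiated. Our final conditions give
\[
k=a_+k_+-a_-k_-,\qquad a_\pm=\Big(\frac{1\pm2\nu}{4\nu}+o(1)\Big)AT_*^{-\frac12\mp\nu}>0 .
\]
So $|k^{(i)}(t)|\lesssim\epsilon\langle t\rangle^{\mu-1-i}$ on $[-1,T+1]$. For $1\le t\le T$,
\begin{equation}\label{sign}
B^2tk+\tfrac12t^2\dot k=\nu(\tfrac12-\nu)a_+t^{\frac12+\nu}+\nu(\tfrac12+\nu)a_-t^{\frac12-\nu}+O(\epsilon).
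\end{equation}
Both main terms are positive, and their sum is at most $CA$.

\emph{Step 2: an approximate solution.} Use the sheared coordinates $(z,y)=(x-ty,y)$, with dual variables $(j,\eta)$. For $j\ne0$ let $\psi$ be the stream function, so $u=\nabla^\perp_{x,y}\psi$, and let $\omega$ be the vorticity. The linearized equations are
\[
\partial_t\omega=\partial_z\theta,\qquad\partial_t\theta=-B^2\partial_z\psi,\qquad\hat\omega=-j^2\langle t-\eta/j\rangle^2\hat\psi .
\]
Thus $\hat\theta$ solves (\ref{kel}) in the variable $t-\eta/j$; compare \cite{YL}. Let $f=f_n$ with $n\approx A^2$, and let $\chi(y)=(\frac2y\sin\frac y2)^2$, whose Fourier transform is supported in $[-1,1]$. Define a linear solution $(u^{(1)},\theta^{(1)})$, without zero mode, by
\[
\hat\theta^{(1)}=B^2\hat f(j)\hat\chi(\eta)\,k(t-\eta/j).
\]
For $2\le l\le J$, let $(u^{(l)},\theta^{(l)})$ solve the linearized equations with forcing $-\sum_{i+i'=l}u^{(i)}\cdot\nabla(u^{(i')},\theta^{(i')})$ and zero data at time $T$. All frequencies satisfy $|j|\le Jn$ and $|\eta|\le J$. So the following $L^2$ bounds also hold in $L^\infty$ and for derivatives in $(z,y)$. We write $(U,0)$ and $\theta_0$ for the zero modes, and claim that
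\begin{equation}\label{orders}
\|\omega^{(l)}_{\ne}\|+\langle t\rangle\|\theta^{(l)}_{\ne}\|+\langle t\rangle^2\|\psi^{(l)}_{\ne}\|\lesssim\epsilon^l\langle t\rangle^\mu,\qquad
\|U^{(l)}\|+\|\theta_0^{(l)}\|\lesssim\epsilon^l\langle t\rangle^{2\mu-2}.
\end{equation}

This holds for $l=1$. In the sheared coordinates $u\cdot\nabla=\mathcal U\cdot\nabla_{z,y}$, where $\mathcal U=(U,0)+\nabla^\perp_{z,y}\psi_{\ne}$. By induction, the forcing of $(\omega_{\ne}^{(l)},\langle t\rangle\theta_{\ne}^{(l)})$ is $O(\epsilon^l\langle t\rangle^{3\mu-2})$. By the behavior of $k_\pm$, the linear propagator of this pair from $t'$ back to $t\le t'$ is $O((\langle t\rangle/\langle t'\rangle)^\mu)$. Since $2\mu<1$, Duhamel's formula gives the first bound. For the zero modes, $\partial_tU$ and $\partial_t\theta_0$ are $-\partial_y$ of the $z$-averages of $u_1u_2$ and $\theta u_2$. At order $l$ these are $O(\epsilon^l\langle t\rangle^{2\mu-3})$, which gives the second bound.

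From now on $u,\theta,\psi,p$ denote the sums over $l\le J$. They solve (\ref{bou}) up to $O(\epsilon^{J+1})$. Since $\epsilon\langle t\rangle^\mu\le C$, we have
\begin{equation}\label{main}
\theta_{\ne}=B^2\chi fk+O(\epsilon\langle t\rangle^{-1}),\qquad\partial_z\psi=-\chi f\dot k+O(\epsilon\langle t\rangle^{-2}).
\end{equation}
The divergence of the momentum equation gives $\Delta p_{\ne}=-t\partial_z\theta+O(\epsilon)$, where $\Delta=\partial_z^2+(\partial_y-t\partial_z)^2$. Hence
\begin{equation}\label{press}
p_{\ne}=O(\epsilon\langle t\rangle^{\mu-2}),\qquad t^2\partial_z^2p=-B^2tk\,\chi f'+O(\epsilon).
\end{equation}
The vertical momentum equation gives $\partial_y^2p_0=O(\epsilon)$.

\emph{Step 3: the Lagrangian map.} Solve $\dot\Phi=\mathcal U(t,\Phi)$ with $\Phi(T_*,a)=a$. Put $X=\bar F\Phi$, and $\vartheta=\theta(T_*)$ in the sheared coordinates. At radius $A^{-2}$ the norm of $\mathcal U(t)$ is $O(\epsilon\langle t\rangle^{\mu-2})$, which is integrable in time. At a fixed time, Taylor's formula gives $\|\phi(a+w)\|_\varrho\le\|\phi\|_{\varrho+C\|w\|_\varrho}$. So Picard iteration gives $\Phi-a=O(\epsilon)$ at radius $\frac12A^{-2}$.

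We have $\det F=1$. Integrating the buoyancy equation along particles shows that $\Theta e_2-\ddot X$ equals the gradient of the total pressure at $X$, up to $O(T_*^C\epsilon^J)$ at this radius. Thus $\mathcal C(X)=0$ and $\mathcal R(X)=O(T_*^C\epsilon^J)$, and $H$ is the Hessian of the total pressure up to the same error.

\emph{Step 4: coercivity.} For $u=\nabla^\perp\psi$ one has $\zeta\times(\nabla u)\zeta=\nabla^2\psi\,\zeta\cdot\zeta$. So the integrand of $Q-\bar Q$ is
\[
-\big((\zeta_1-t\zeta_2)\partial_z+\zeta_2\partial_y\big)^2\big(p+\tfrac12\psi\big)_{\ne}+O(\epsilon)\zeta_2^2+O(T_*^C\epsilon^J)|\zeta|^2 .
\]
For $t\le1$ this is $O(\epsilon)|\zeta|^2$. For $t\ge1$, by (\ref{orders})--(\ref{press}), it equals
\[
\chi f'\,\big(B^2tk+\tfrac12t^2\dot k\big)\Big(\frac{\zeta_1}t-\zeta_2\Big)^2+O(\epsilon)\Big(\frac{\zeta_1^2}{t^2}+\zeta_2^2\Big).
\]
By (\ref{fejer}) and (\ref{sign}), in both cases it is at least $-CA^{-1}(\zeta_1^2/t^2+\zeta_2^2)$. Hardy's inequality $\int\zeta_1^2/t^2\le4\int\dot\zeta_1^2$ and (\ref{Qbar}) now give $\cc(X)\ge c$. So $X$ is admissible of size $T_*^2$.

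\emph{Step 5: the state.} At $a=0$ and for $|t-T_*|\le2h$, (\ref{orders}) and (\ref{main}) give
\[
\partial_t\nabla\Phi=O(T_*^{-2}),\qquad\partial_t\partial_1\Phi_2=-\dot k+O(\epsilon T_*^{-2}).
\]
Let $\tau^0=(1,(b-1)/T_*)=(1,\xi-k(T_*))$. It follows that
\[
F\tau^0=v^0+\big(O(\epsilon),O(\epsilon/T_*)\big)\ \text{ in }C^1_r,\qquad g\cdot\tau^0=B^2\xi(1+O(\epsilon)).
\]
By (\ref{kstate}), $\tau=\tau^0/(g\cdot\tau^0)$ satisfies (\ref{normal}) with error $o(b^{10})$. Also $|\tau_2|\ge c/A$.

\medskip
\begin{proof}[Proof of Theorem \ref{thm1}]
For $J$ large, Lemma \ref{newton} makes $X$ exact by a correction which is smaller in $C^2_tH^m$ than any prescribed power of $1/T_*$. The new solution is admissible of size $P=T_*^C$. Its central path is a $(P,b)$-state, and $b=A^{-1/30}\le(\log P)^{-120}$. Moreover $Y(0)$, $\dot Y(0)$ and $\vartheta$ are $O(\epsilon)$ in $H^m$. Proposition \ref{cascade} and (\ref{euler}) give data in $H^\infty$, of $H^m$ norm at most $T_*^{-\mu}(\log T_*)^{C_m}$, with $T^*\le2T_*$. It remains to choose $T_*$ so that this bound equals $\varepsilon$.
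\end{proof}

\subsection{The case $B^2\ge\frac14$}

Now (\ref{Qbar}) is no longer uniformly coercive on long intervals. We first run two cycles on the path $F^K$, and then realize all seven waves with $t_0$ close to the final time. Take $A=T_*^{9/20}$, $\vartheta=0$ and $g=B^2e_2$. Here $\lesssim$ again allows a power of $\log T_*$.

Put $\mathcal G=A(t/T_*)^{1/2}$. As a function of $\log t$, the ratio $\mathsf g=G/\mathcal G$ satisfies
\[
\mathsf g''+(B^2-\tfrac14)\mathsf g=O\big(t^{-2}(|\mathsf g|+|\mathsf g'|)\big),
\]
with $\mathsf g=1$ and $\mathsf g'=\frac12-\frac1A$ at $t=T_*$. So $|\mathsf g|+|\mathsf g'|\lesssim1$ for $1\le t\le T$, and
\begin{gather}
|k|+|\dot k|\lesssim T_*^{-1/20}\quad(0\le t\le T),\label{ksmall}\\
\mathsf g'^2+(B^2-\tfrac14)\mathsf g^2=B^2+o(1)\quad(T_*^{1/8}\le t\le T).\label{inv}
\end{gather}

Let $t_-=(1-c_0)T_*$, with $c_0$ small. On $[t_-,T]$ we have $\sg[k]\ge\frac12B^2A$, and $\zeta_2^2\le4(t\zeta_2-\zeta_1)^2/\langle t\rangle^2+2\zeta_1^2/t^2$. Lemma \ref{shear}, (\ref{Qbar}) and Poincar\'e's inequality give $\cc(F^K)\ge\frac14$ on this interval. By (\ref{kstate}), $F^K$ and $\tau=(1,\xi)/(B^2\xi)$ form a $(T_*^2,b)$-state on $[t_-,T]$. The next lemma controls the earlier history of the waves.

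\begin{lem}\label{back}
If $|v-v^0|\le T_*^{-3}$ on $[0,t_-]$, then the propagator of
\[
\dot\alpha=W/|v|^2,\qquad\dot W=-B^2\xi v_2\alpha
\]
between any two times in $[0,t_-]$ has norm at most $\exp((\log T_*)^C)$.
\end{lem}

\begin{proof}
Since $v_1^0-tv_2^0=1$, we have $|v^0|\ge1/\langle t\rangle$, and $|v|$ is comparable to $|v^0|$. On $[0,T_*^{1/8}]$ the product of $\int|v|^{-2}$ and $\int B^2\xi|v_2|$ is at most $CT_*^{-1/20}$. So the propagator there is bounded by $T_*^C$.

On $[T_*^{1/8},t_-]$ we have $\mathcal G\ge T_*^{1/80}$ and $\xi t=(1+o(1))\mathcal G\sqrt{t/T_*}$. Suppose that $|v_1^0|+t|\dot v_1^0|\le c_1\mathcal G$ at some time. By (\ref{v0}), both $\mathsf g$ and $2\mathsf g'$ then equal $\sqrt{t/T_*}+O(c_1)$. The left side of (\ref{inv}) is then $B^2t/T_*+O(c_1)$, which is impossible for small $c_1$. Hence
\[
|v_1^0|+t|\dot v_1^0|\ge c_1\mathcal G,\qquad t|v_2^0|+t|\dot v^0|+t^2|\ddot v_1^0|\lesssim\mathcal G .
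\]
The interval therefore splits into at most $(\log T_*)^C$ pieces, on each of which $|v_1^0|\ge c\mathcal G$ or $t|\dot v_1^0|\ge c\mathcal G$. Together with $|v^0|\ge1/\langle t\rangle$ this gives $\int\mathcal G/(t|v^0|)\,dt\lesssim1$. Since $|\xi v_2|\lesssim(\mathcal G/t)^2$, the energy $\mathcal E=(\mathcal G\alpha/t)^2+W^2/|v^0|^2$ satisfies
\[
|\dot{\mathcal E}|\lesssim\Big(\frac{\mathcal G}{t|v^0|}+\frac1t\Big)\mathcal E ,
\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Apply Proposition \ref{cycle} twice, with $t_-$ as the left endpoint: first with $N=1$, and then with a large $N$ to be chosen. Let $t_0$ be the left end of the window produced by the first cycle, and let $T$ now be the final time of the second. Then $T_*^{-C}\le T-t_0\le T_*^{-2}$.

Extend the six amplitudes to $[0,t_-]$, one after another. Their Cauchy data at $t_-$ are at most $\exp(-T_*^c)$, and their directions are within $2T_*^{-20}$ of $\tau$. So Lemma \ref{back} applies inductively, and all six are at most $\exp(-T_*^c)$ in $C^2[0,t_-]$, with a smaller $c$.

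Together with $(e_2,k)$ we now have seven waves on $[0,T]$, added successively to $\bar F$. Let $K_1,\dots,K_7$ be the increments of the path. They have the following properties.
\begin{itemize}
\item By (\ref{ksmall}), $|K_j(0)|+|\dot K_j(0)|\lesssim T_*^{-1/20}$.
\item On $[t_0,T]$ the negative part of each $\sg$ is smaller than any power of $1/T_*$.
\item The norms $\|K_j\|_{C^2[0,T]}$ for $j\le6$ and $\|K_7\|_{C^2[0,t_0]}$ are at most $T_*^C$, with $C$ independent of $N$. Also $\|K_7\|_{C^2[0,T]}\le T_*^{C_N}$.
\end{itemize}

Put $\Lambda_1=\exp(T_*^{C_1})$ and $\Lambda_{j+1}=\Lambda_j^+$. By (\ref{Qbar}), Couette flow has $\cc\ge\frac14$ on the short interval $[t_0,T]$, and it is admissible of size $\Lambda_1$. Add the seven waves by Proposition \ref{packet} with $\Lambda=\Lambda_1,\dots,\Lambda_7$. At each step use the amplitude for the actual central path which has the prescribed Cauchy data at time $T$. By Gronwall's inequality, one step multiplies the $C^2$ error of the central path by at most $T_*^{C_N}\exp(T_*^C)$, and adds at most $1/\Lambda_1$ to it. So we can fix $C_1$, independently of $N$, such that for large $T_*$ all errors stay below $\Lambda_1^{-1/2}$ and the hypotheses hold at every step.

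The result is exact and admissible of size $P=\exp(T_*^{3^7C_1})$. Its central path on $[t_0,T]$ is a $(P,b')$-state with $b'\le T_*^{-N}$. We choose $N\ge120\cdot3^7C_1$, so that $b'\le(\log P)^{-120}$. By Proposition \ref{packet}(ii), $Y(0)$ and $\dot Y(0)$ tend to zero in $W^{1,\infty}\cap H^1$ as $T_*\to\infty$. Proposition \ref{cascade} with $m=3$ and (\ref{euler}) finish the proof.
\end{proof}

\end{document}
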